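\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\theoremstyle{definition}
\newtheorem{nul}{}[section]
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prp}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{nul}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\TC}{TC}
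\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}

\title[Negative $K$-theory of chromatic spheres]{Negative $K$-theory and finiteness obstructions for chromatic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

A theorem of Bass says that a regular noetherian ring has no negative $K$-groups. This vanishing persists for a good many nonconnective ring spectra. Building on work of Blumberg and Mandell \cite{BM}, Barwick and Lawson \cite{BL} found a regularity condition on a connective $E_1$ ring $\Lambda$ under which the localization $L$ that kills the truncated perfect modules sits in a fiber sequence
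\begin{equation*}
K(\pi_0\Lambda)\to K(\Lambda)\to K(L\Lambda).
\end{equation*}
Their examples of $L\Lambda$ include $\mathrm{KO}$ and $\mathrm{Tmf}$. If $\pi_0\Lambda$ is noetherian, then $K_i(L\Lambda)=0$ for $i<0$, and $K_0(L\Lambda)$ is a quotient of $K_0(\pi_0\Lambda)$.

The rings for which one would most like such a description are the chromatic localizations $L_n\SS$ and $L_{K(n)}\SS$ of the sphere, which are the subject of Waldhausen's program \cite{Wal}. They have some claim to regularity, since the moduli stack of formal groups of height at most $n$ is regular. At height one, Levy \cite{Levy} expressed their $K$-theory in terms of discrete rings and topological cyclic homology. We prove here that at large heights they behave quite differently from the rings $L\Lambda$. Throughout, $K$ is nonconnective $K$-theory, and $\sK_n$ is the $\infty$-category of compact $K(n)$-local spectra, which is the kernel of $\Perf(L_n\SS)\to\Perf(L_{n-1}\SS)$.

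\begin{thm*} Let $p$ be an odd prime, let $n\geq 2$, and suppose that
\begin{equation*}
2p-1-n\leq i\leq 2p-2.
\end{equation*}
Then the image of $K_i(\sK_n)\to K_i(L_n\SS)$ contains an infinite elementary abelian $p$-group. If moreover $i\leq-2$, then $K_i(L_{K(n)}\SS)$ contains such a group, and so does $K_i$ of the $\infty$-category of dualizable $K(n)$-local spectra.
\end{thm*}

Thus at each odd prime the negative $K$-theory of the chromatic spheres reaches arbitrarily far down as the height grows. Degrees $0$ and $-1$ have concrete meanings.

\begin{cor*} Let $p$ be odd.
\begin{enumerate}
\item If $n\geq 2p-1$, there is a compact $K(n)$-local spectrum that is not a finite cell $L_n\SS$-module. In particular it is not the localization of a finite spectrum. Both $\sK_n$ and $\Perf(L_n\SS)$ have uncountably many dense triangulated subcategories.
\item If $n\geq 2p$, then neither $\sK_n$ nor $\Perf(L_n\SS)$ is equivalent to $\Perf(L\Lambda)$ for a regular $E_1$ ring $\Lambda$ with $\pi_0\Lambda$ noetherian.
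\end{enumerate}
\end{cor*}

Let us describe the proof. There is a regular model $\sS$ for $\Perf(L_n\SS)$, and with it a localization sequence, at every prime. The model is a stack rather than a ring, and once $n\geq p-1$ it has infinite cohomological dimension, so the usual trace methods do not apply to it. They do apply to an ideal $\sD\subset\sS$, which does not contain the unit. We decompose $\TR(\sD)$ according to the conjugacy classes of automorphisms of formal groups. Near an automorphism that generates a suitable field $F$ of degree $n$ over $\QQ_p$, the difference between $\sD$ and $\sS$ disappears. What remains there is the cohomology of the centralizer $\cO_F^{\times}$, which is that of an $n$-torus. This cohomology carries the class of $1+\alpha_1$ from degree $2p-2$ down to degree $2p-1-n$. There are infinitely many conjugacy classes at which to do this.

The argument does not cover $p=2$, where every centralizer has torsion. It says nothing about the finite localizations $L_n^f\SS$, and we do not claim that the range of degrees is sharp.

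\subsection*{Earlier work} The closest result is Levy's at height one \cite{Levy}. It already exhibits infinitely generated $K$-groups, and our way of detecting classes, by d\'evissage followed by a relative trace, is modeled on it. Locally constant functions on a Galois group appear in $\THH$ in \cite{BHLS}. The model $\sS$ is a form of Pstr\k{a}gowski's synthetic spectra \cite{Pst}, and the ideal $\sD$ comes from the proof of the smash product theorem \cite{Rav}. We rely on the trace methods of Levy and Sosnilo \cite{LS} for categories of finite cohomological dimension. They announce forthcoming formulas of Levy, in terms of $\TC$, for certain $K(n)$-local and $L_n$-local categories. We know of no earlier nonvanishing result for the negative $K$-groups of these spheres.


\section{A regular model}

\begin{nul}\label{setup} Fix an odd prime $p$ and a height $n$. Let $E$ be the Morava $E$-theory of the Honda formal group over $\FF_p$, so that $\pi_*E=E_0[u^{\pm1}]$, where $E_0=\ZZ_p[[u_1,\dots,u_{n-1}]]$ has maximal ideal $\fm$. Put
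\begin{equation*}
e^k=\tau_{\geq0}(E^{\otimes(k+1)}),\qquad e=e^0,\qquad \sQ=\Tot\Mod(e^{\bullet}).
\end{equation*}
The cofaces of $e^\bullet$ are flat, and $\pi_0e^{\bullet}$ presents the stack $\sM$ of formal groups of height at most $n$ over $\ZZ_{(p)}$. So $\sQ$ has a left complete t-structure whose heart consists of the quasicoherent sheaves on $\sM$. We write $f^*\colon\sQ\to\Mod(e)$ for the projection and $\Gamma$ for maps out of the unit.

A spectrum $X$ gives an object $\nu X=\tau_{\geq0}(E^{\otimes(\bullet+1)}\otimes X)$ of $\sQ$. Put $\cO(k)=\nu S^{-2k}$. There are cofiber sequences
\begin{equation*}
\Sigma^2\cO(k+1)\xrightarrow{\ \tau\ }\cO(k)\to\omega^k.
\end{equation*}
If $X$ is finite with even cells, then $\nu X$ is a vector bundle, and it is an iterated extension of the $\cO(k)$.

Let $\sS\subset\sQ$ be the thick subcategory generated by the $\cO(k)$. It is a rigid symmetric monoidal $\infty$-category. Base change along $e^\bullet\to\pi_0e^\bullet$ gives a functor to $\sS_0=\Perf(\sM)$. By the Hopkins--Ravenel theorem, $\Tot\Mod(E^{\otimes(\bullet+1)})$ is the $E(n)$-local category (see \cite{Mat}), so inverting $\tau$ gives a functor $\sS\to\Perf(L_n\SS)$.
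\end{nul}

Write $\widetilde K$ for the fiber of $K(\sS)\to K(\sS_0)$, and $G(\sM)$ for the $K$-theory of coherent sheaves.

\begin{prp}\label{loc} There is a fiber sequence
\begin{equation*}
\widetilde K\to K(L_n\SS)\to G(\sM)/(1-\omega).
\end{equation*}
For every $i$, the kernel of $\widetilde K_i\to K_i(L_n\SS)$ is finitely generated.
\begin{proof} Let $\mathscr{T}\subset\sS$ consist of the truncated objects. Every coherent sheaf on $\sM$ has a finite filtration with quotients $\omega^k/I_h$, where $I_h=(p,v_1,\dots,v_{h-1})$ and $0\leq h\leq n$ \cite{HS05}. These sheaves lie in $\sS$. Hence $\mathscr T$, like $\sS_0$, has a bounded t-structure whose heart is the noetherian category of coherent sheaves. By \cite{Bar} and \cite{AGH}, both have $K$-theory $G(\sM)$.

The cofiber of $\tau$ lies in $\mathscr T$, and $\tau$ is nilpotent on truncated objects. So maps from $\cO$ to $\cO(j)$ in $\sS/\mathscr T$ are, up to a shift,
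\begin{equation*}
\colim_k\Tot\tau_{\geq-2k}E^{\otimes(\bullet+1)}\simeq\Tot E^{\otimes(\bullet+1)}\simeq L_n\SS.
\end{equation*}
Thus $\Perf(L_n\SS)$ is the idempotent completion of $\sS/\mathscr T$, and we have a fiber sequence
\begin{equation*}
G(\sM)\to K(\sS)\to K(L_n\SS).
\end{equation*}
The image in $\sS_0$ of a coherent sheaf $N$ has homotopy sheaves $N$ in degree $0$ and $\omega\otimes N$ in degree $3$. By additivity, the composite $G(\sM)\to K(\sS)\to K(\sS_0)$ is $1-\omega$. This proves the first claim.

Filter coherent sheaves by the heights in their support. The quotient at height $0$ contributes $\bigoplus_{\ZZ}K(\QQ)$ to $G(\sM)$, with $\omega$ shifting the summands. The quotient at each positive height is a length category with finitely many simple objects, whose endomorphism fields are finite. So the cofiber of $K(\ZZ_{(p)})\to G(\sM)/(1-\omega)$ has finitely generated homotopy groups. On $K(\ZZ_{(p)})$, the boundary map of our sequence factors through the relative $K$-theory of $\SS_{(p)}\to\ZZ_{(p)}$, whose homotopy groups are finite \cite{DGM}. The boundary map therefore has finitely generated image in each degree.
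\end{proof}
\end{prp}


\section{Finite cohomological dimension}

We use the main step in the proof of the smash product theorem (\cite[\S8.3]{Rav}; see also \cite{Mat}). There are a nonzero finite $p$-local spectrum $P$ with even cells and an integer $d$ such that
\begin{equation*}
H^s(\sM,E_0P\otimes N)=0\quad\text{for all $s>d$ and all quasicoherent $N$.}
\end{equation*}
Let $\sD\subset\sS$ be the thick ideal generated by $\nu P$, and put $Q=\nu P\otimes\nu P^{\vee}$.

\begin{prp}\label{gen} The objects of $\sD$ are compact in $\sQ$, and they generate it.
\begin{proof} By left completeness, $\Gamma(\nu P\otimes-)$ takes connective objects to $(-d)$-connective spectra. It preserves filtered colimits of uniformly truncated objects, so it preserves all colimits. As $\sD$ is closed under duality, its objects are compact. Write $E$ as a filtered colimit of finite spectra $X_\alpha$ with even cells \cite{HS99, Pst}. For any $N\in\sQ$,
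\begin{equation}\label{adams}
\colim_\alpha\map(Q\otimes\nu X_\alpha^{\vee},N)\simeq\map(Q,\nu E\otimes N)\simeq\map_e(f^*Q,f^*N),
\end{equation}
and this vanishes only if $N=0$.
\end{proof}
\end{prp}

So $\Ind(\sS)\to\sQ$ is a symmetric monoidal localization that restricts to an equivalence on $\Ind(\sD)$. Write $f^*$ also for the composite $\Ind(\sS)\to\Mod(e)$, let $f_*$ be its right adjoint, and put $A=f_*e$. This is a commutative algebra whose image in $\sQ$ is $\nu E$. We have $f_*f^*\simeq A\otimes-$ and $f^*f_*\simeq e^1\otimes_e-$.

\begin{prp}\label{nil} The ideal $\sD$ lies in the thick ideal of $\Ind(\sS)$ generated by $A$.
\begin{proof} Let $J$ be the fiber of the unit of $A$. It is enough to show that $\nu P\otimes J^{\otimes m}\to\nu P$ is null for large $m$, and this can be checked in $\sQ$. There $\Sigma^mJ^{\otimes m}$ is flat. A coherent sheaf has a resolution by vector bundles of length at most $n$. By Baer's criterion, then, every sheaf $E_0P\otimes N$ has injective dimension at most $d+n$. The homotopy sheaves of $\nu P$ have this form, so the Postnikov tower shows that the map is null if $m>d+n$.
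\end{proof}
\end{prp}

\begin{prp}\label{dgm} The spectrum $\THH(\sD)$ is bounded below. If $R\to R'$ is a map of connective $E_1$ rings that is an isomorphism on $\pi_0$, then the trace identifies the relative $K$-theory of $\sD\otimes R\to\sD\otimes R'$ with its relative $\TC$.
\begin{proof} Levy and Sosnilo \cite{LS} prove that a small stable $\infty$-category with a bounded heart structure of finite cohomological dimension has a finite resolution, spliced from localization sequences, by categories of perfect modules over connective rings. Given such a resolution, both claims follow from the connective case \cite{DGM}.

We check the hypothesis. Let $\sD_{\geq0}$ consist of the connective objects and $\sD_{\leq0}$ of their duals. These classes have the required closure properties, and every object lies in a shift of each. Two conditions remain.

First, we need a uniform lower bound on maps from $\sD_{\leq0}$ to $\sD_{\geq0}$. Any $X\in\sD$ is the realization of $X\otimes Q^{\otimes(\bullet+1)}$, and $\Gamma(X\otimes-)$ preserves colimits. So $\Gamma(X)$ is $(-d)$-connective for all $X\in\sD_{\geq0}$, which gives the bound.

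Second, we need every $X\in\sD$ to be an extension of an object of $\Sigma\sD_{\geq0}$ by an object of $\sD_{\leq0}$. Suppose $X$ is $k$-connective with $k\leq0$. The trace $f^*Q\to e$ is onto and $\pi_kf^*X$ is finitely generated. By \eqref{adams}, there is a vector bundle $Y\in\sD$ with a map $\Sigma^kY\to X$ that is onto on $\pi_k$. Pass to the cofiber and repeat.
\end{proof}
\end{prp}


\section{Idempotents in $\TR$}

\begin{nul} We recall $\TR$ with coefficients \cite{LM, KMN}, in its $p$-typical form. The letter $w$ denotes a power of $p$. A \emph{polygonic spectrum} $\mathbf X$ consists of spectra $\mathbf X_w$ with $C_w$-action and equivariant maps $\varphi\colon\mathbf X_w\to\mathbf X_{pw}^{tC_p}$. The spectrum $\TR(\mathbf X)$ is the equalizer of
\begin{equation*}
\varphi,\can\colon\prod_w\mathbf X_w^{hC_w}\rightrightarrows\prod_w(\mathbf X_{pw}^{tC_p})^{hC_w}.
\end{equation*}
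Its maps to the $\mathbf X_w$ are the \emph{ghost components}. If the $\mathbf X_w$ are bounded below, then $\TR(\mathbf X)$ is the limit of a tower $\TR^k(\mathbf X)$ with layers $(\mathbf X_w)_{hC_w}$.

A small stable $\infty$-category $\mathscr C$ with a bimodule $M$ gives a polygonic spectrum $\bT(\mathscr C;M)$ with terms $\THH(\mathscr C;M^{\otimes w})$, and this construction is lax symmetric monoidal. (See \cite{KMN, DKNP} for rings. The same cyclic bar construction and Tate diagonal apply to categories with a bimodule \cite{HNS}.) If $\phi\in\pi_0M(Y,Y)$, then by naturality $\varphi(\tr\phi)=\can(\tr\phi^p)$.

For $X\in\Ind(\sS)$, write $T(X)$ and $\bT(X)$ for $\THH$ and $\bT$ of $\sS$ with coefficients in the bimodule $X\otimes-$. Thus $\bT(X)_w=T(X^{\otimes w})$. By rigidity, $T(X)$ is the spectrum of maps from the unit to $X\otimes\int^{Y\in\sS}Y^\vee\otimes Y$. Let $\sH$ be the image of this coend in $\sQ$. Then $f^*\sH=T(A)$, and $T(X)=\Gamma(\sH\otimes X)$ for $X\in\sD$.
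\end{nul}

\begin{lem}\label{desc} For $X\in\sD$, we have $\bT(X)\simeq\Tot\bT(X\otimes A^{\otimes(\bullet+1)})$ as polygonic spectra.
\begin{proof} By Proposition \ref{nil}, every exact functor satisfies descent along $A^{\otimes w}$ at the object $X^{\otimes w}$. Apply this to $T$ and to $Y\mapsto T(Y^{\otimes p})^{tC_p}$. The latter is exact because the cross terms are induced.
\end{proof}
\end{lem}

\begin{nul}\label{cycles} By cyclic invariance, $T(A^{\otimes r})\simeq\THH(e;(e^1)^{\otimes_er})$. This is a connective $E_\infty$ ring. Its $\pi_0$ is the ring of functions on the scheme $Z_r$ of cycles
\begin{equation*}
x_1\xrightarrow{g_1}x_2\to\cdots\to x_r\xrightarrow{g_r}x_1,
\end{equation*}
where the $x_j$ are points of $\Spec E_0$ and the $g_j$ are isomorphisms of their formal groups. The group $C_r$ rotates cycles, and the cofaces compose adjacent isomorphisms. We call $g_r\cdots g_1$ the \emph{monodromy} of the cycle.

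If $Y$ is a vector bundle, a map $\phi\colon Y\to A^{\otimes r}\otimes Y$ gives an endomorphism of the fiber of $Y$ at each cycle, and $\tr\phi$ is the trace of that endomorphism. Every function on $Z_r$ arises in this way, because $\pi_0e^1$ is the union of the matrix coefficients of the bundles $\nu X_\alpha$.

Now let $g$ be an automorphism of a formal group of height $h\leq n$ over a field of characteristic $p$. It generates a finite extension of $\QQ_p$. If $g$ is a principal unit there, let $\lambda(g)$ be the power of degree $n!$ of the minimal polynomial of $\log g$ over $\QQ_p$. Otherwise put $\lambda(g)=\infty$. So $\lambda$ takes values in $\QQ_p^{n!}$ with an isolated point adjoined. Let a $p$-adic number act on polynomials by scaling their roots. Then $\lambda(g^p)=p\lambda(g)$.
\end{nul}

\begin{lem}\label{cont} The function $\lambda$ of the monodromy is continuous on $Z_r\otimes\FF_p$.
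\begin{proof} On the stratum of height $h$, Lazard's theorem identifies the automorphism scheme, after a pro-(finite \'etale) cover, with the constant group of units in the maximal order of a division algebra. There $\lambda$ is a power of the reduced characteristic polynomial of the logarithm, so it is continuous. As there are finitely many strata, $\lambda$ is continuous for the constructible topology.

It remains to see that $\lambda$ is constant along specializations. Let $g$ be an automorphism of a formal group over a local domain of characteristic $p$. Its minimal polynomial at the generic point kills $g$ over the whole domain, and hence at the closed point. This polynomial is irreducible, so it is the minimal polynomial there too.
\end{proof}
\end{lem}

\begin{prp}\label{idem} For each compact open $U\subset\QQ_p^{n!}$, there is a unique idempotent
\begin{equation*}
\varepsilon_U\in\pi_0\Tot\TR\bigl(\bT(A^{\otimes(\bullet+1)})\bigr)^{\wedge}_p
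\end{equation*}
whose $w$-th ghost component is the indicator function of the set where $\lambda\in wU$.
\begin{proof} The functor that sends an $E_\infty$ ring to its set of idempotents preserves limits. The idempotents of $T(A^{\otimes r})^\wedge_p$ are the closed and open subsets of $Z_r\otimes\FF_p$. By Lemma \ref{cont}, the indicator functions are idempotents. They are invariant under rotation and compatible with the cofaces.

We have only to check the equalizer condition. Let $\epsilon$ be the indicator of $\lambda\in wU$ on $Z_r$, and $\epsilon'$ that of $\lambda\in pwU$ on $Z_{pr}$. We claim that $\varphi(\epsilon)=\can(\epsilon')$ in $\pi_0R^{tC_p}$, where $R=T(A^{\otimes pr})^\wedge_p$.

Since $R$ is connective, $R^{tC_p}$ is the limit of the $(\tau_{\leq m}R)^{tC_p}$ \cite[I.2.6]{NS}, and the layers are modules over $(\pi_0R)^{tC_p}$. So two idempotents of $R^{tC_p}$ agree if they agree at the geometric points of the $\FF_p$-algebra $\widehat H^0(C_p,\pi_0R)$. At such a point all transfers vanish, so it lifts to a geometric point of $Z_{pr}$ fixed by $C_p$. This is the $p$-fold repetition $z^p$ of a cycle $z\in Z_r$ in characteristic $p$.

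Choose $\phi$ with $\tr\phi\equiv\epsilon$ modulo $p$, and let $m$ be the endomorphism that $\phi$ defines at $z$. The value of $\varphi(\epsilon)$ at $z^p$ is that of $\tr\phi^p$, namely
\begin{equation*}
\tr(m^p)=\tr(m)^p=\epsilon(z).
\end{equation*}
The monodromy of $z^p$ is the $p$-th power of that of $z$. Hence $\epsilon'(z^p)=\epsilon(z)$ as well.
\end{proof}
\end{prp}

\begin{nul}\label{M} Put $q=2p-3$ and $V=\Sigma^q\SS/p$. The polygonic spectrum we need is
\begin{equation*}
\bM=\bT(\sD;V),\qquad\bM_w=\THH(\sD)\otimes V^{\otimes w}.
\end{equation*}
Let $C=\colim X_\beta$, with $X_\beta\in\sD$, be the colocalization of the unit of $\Ind(\sS)$ onto $\Ind(\sD)$. Cyclic invariance gives
\begin{equation*}
\bM\simeq\bT(C\otimes V)\simeq\colim\bT(X_\beta\otimes V).
\end{equation*}
By Lemma \ref{desc}, each $\varepsilon_U$ splits off a polygonic summand $\varepsilon_U\bM$. On the $w$-th term it acts through the idempotent of $\sH^\wedge_p$ given by $\lambda\in wU$.

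By Proposition \ref{dgm}, the connectivity of $\bM_w$ tends to infinity with $w$. So in any fixed degree, $\TR(\bM)$ agrees with some $\TR^k(\bM)$, and its homotopy group is killed by a power of $p$.
\end{nul}


\section{Localization at a regular automorphism}

\begin{nul}\label{F} From now on $n\geq2$. Let $\cO_D$ be the endomorphism ring of the Honda formal group over $k=\overline{\FF}_p$. Let $\Pi\in\cO_D$ be the Frobenius, so that $\Pi^n=p$, and put $F=\QQ_p(\Pi)$. The group $\cO_F^\times=\mu\times H$ acts on $E$, where $\mu=\mu_{p-1}$ and $H=1+\Pi\cO_F$.

The field $F$ has no nontrivial $p$-th root of unity. Otherwise $p-1$ would divide $n$, and $F$ would contain $(p-1)$-st roots of both $p$ and $-p$, hence of $-1$. This is impossible, as its residue field is $\FF_p$. So $H\cong\ZZ_p^n$.

Define a surjective homomorphism $t_1\colon H\to\FF_p$ by $h\equiv1+t_1(h)\Pi$ modulo $\Pi^2$. The logarithm is open, so we may choose $g\in H$ with $t_1(g)\neq0$ and $\QQ_p(\log g)=F$. Extend it to a basis $g,h_1,\dots,h_{n-1}$ of $H$ with $t_1(h_j)=0$. Let $H'\cong\ZZ^{n-1}$ be the discrete group generated by the $h_j$, and put
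\begin{equation*}
G=\mu\times\langle g\rangle\times H'.
\end{equation*}
On $p$-local spectra, $(-)^{hG}$ is a retract of a finite limit.

Let $\gamma=g^a$, where $a$ is a positive integer prime to $p$. The polynomials $\lambda(\gamma)$ for different $a$ are distinct. Write $\THH(e;\gamma)$ and $\bT(e;\gamma)$ for the theories with coefficients in the bimodule $e$ twisted by $\gamma$. The functor $f^*$ lifts to $\sS\to\Perf(e)^{hG}$, and $\gamma$ is central in $G$. So there is a twisted trace
\begin{equation*}
\bM\to\bY_\gamma=\bT(e;\gamma\otimes V)^{hG},\qquad(\bY_\gamma)_w=\bigl(\THH(e;\gamma^w)\otimes V^{\otimes w}\bigr)^{hG}.
\end{equation*}
It is defined for any coefficients in $\Ind(\sS)$ and is lax monoidal in them. The Amitsur complex of $f^*A$ is split, so the twisted trace is compatible with the $\varepsilon_U$. On $\Spec\pi_0\THH(e;\gamma^w)\otimes\FF_p$ the monodromy is induced by $\gamma^w$, and every point specializes to the closed point. Thus $\lambda$ is constant there with value $w\lambda(\gamma)$. It follows that $\varepsilon_U$ acts on $\bY_\gamma$ as $1$ if $\lambda(\gamma)\in U$, and as $0$ otherwise.
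\end{nul}

\begin{prp}\label{stalk} The twisted trace induces an equivalence
\begin{equation*}
\colim_{U\ni\lambda(\gamma)}\varepsilon_U\bM\simeq\bY_\gamma.
\end{equation*}
\begin{proof} We check the $w$-th term. Put $\delta=\gamma^w$, and let $\sH_\delta$ be the colimit of the summands of $\sH^\wedge_p$ on which $\lambda\in wU$. Let $\mathscr N=(f_*\THH(e;\delta))^{hG}\in\sQ$. We have $f^*C=e$, the $X_\beta$ are compact, and $(-)^{hG}$ preserves colimits. So the map in question is obtained from $\sH_\delta\to\mathscr N$ by applying $\colim_\beta\Gamma(X_\beta\otimes V^{\otimes w}\otimes-)$. It suffices to show that $f^*\sH_\delta\to f^*\mathscr N$ is an equivalence modulo $p$.

An automorphism that generates a field of degree $n$ cannot occur at height less than $n$. Hence, modulo $p$, both sides are bounded below $e$-modules with $\fm$-power torsion homotopy. For such modules we may test after applying $k\otimes_e-$.

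By Lazard's theorem, $k\otimes_ee^1$ is the ring $C(\cO_D^\times,k)$ of locally constant functions. Both maps from $e$ to this ring factor through $\FF_p$. Therefore
\begin{equation*}
L=k\otimes_ef^*\sH\simeq\THH(e;k)\otimes_kC(\cO_D^\times,k).
\end{equation*}
The ring $k\otimes_e\THH(e;\delta)=\THH(e;k)$ is the stalk of $L$ at $\delta$, and $k\otimes_ef^*\sH_\delta$ is the restriction of $L$ to the closed set $O=\{x:\lambda(x)=\lambda(\delta)\}$.

This set is the conjugacy class $\cO_D^\times/\cO_F^\times$ of $\delta$. Indeed, let $x\in O$. By the Skolem--Noether theorem we may conjugate $\log x$ to $\log\delta$, and since $\Pi\in F$ we may do so by a unit. Then $x$ lies in the maximal subfield $F$. It equals $\delta$ because $H$ is torsion-free.

On the other side, $k\otimes_ef^*\mathscr N=R^{hG}$, where
\begin{equation*}
R=k\otimes_ee^1\otimes_e\THH(e;\delta)\simeq C(\cO_D^\times,k)\otimes_k\THH(e;k).
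\end{equation*}
The map $L\to R$ is the composite of the flat map $L\to C(\cO_D^\times,k)\otimes_kL$, the automorphism given by the descent datum of $\sH$, and passage to the stalk at $\delta$. So it is flat. On $\pi_0$ it is induced by $x\mapsto x\delta x^{-1}$, and $G$ acts on $\pi_0R$ by right translation. As a $G$-module, $C(\cO_D^\times,k)$ is $C(O,k)\otimes C(\cO_F^\times,\FF_p)$, so its cohomology is $C(O,k)$, in degree $0$. Every module over $\pi_0L$ is flat. Hence
\begin{equation*}
\pi_*R^{hG}\cong\pi_*L\otimes_{\pi_0L}C(O,k),
\end{equation*}
as required.
\end{proof}
\end{prp}

\begin{cor}\label{classes} Let $0\leq j\leq n-1$, and let $c\in\pi_{-j}\SS^{BH'}$ be a product of $j$ distinct coordinate classes of the torus $BH'$. For every sufficiently small $U\ni\lambda(\gamma)$, there is a class $y_\gamma\in\pi_{q-j}\TR(\varepsilon_U\bM)$ whose first ghost component maps to $c\iota$ in $\pi_{q-j}(\THH(e;\gamma)\otimes V)^{hG}$. Here $\iota$ is the bottom cell of $V$.
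\begin{proof} For reasons of connectivity, $\iota$ is the first ghost component of a class $\kappa\in\pi_q\TR(\bT(\SS;V))$. The unit map $\bT(\SS;V)\to\bT(e;\gamma\otimes V)$ is $G$-invariant. Pulling $c$ back along $G\to H'$, we obtain $c\kappa\in\pi_{q-j}\TR(\bY_\gamma)$. In this degree we may replace $\TR$ by some $\TR^k$, which commutes with the colimit in Proposition \ref{stalk}.
\end{proof}
\end{cor}


\section{The $K$-theory of $L_n\SS$}

\begin{nul}\label{beta} Let $R$ be the free $E_1$ ring on $V$. The reduced $\THH$ of $R$ is the sum over $m\geq1$ of the induced spectra $(V^{\otimes m}\otimes S^1_+)_{hC_m}$. By connectivity this sum is also a product, and it remains so after tensoring with $\THH(\sD)$. So the reduced $\TC$ of $\sD\otimes R$ is the suspension of the integral $\TR$ of $(\sD;V)$ \cite{LM, KMN}, which has $\Sigma\TR(\bM)$ as a summand. On that summand, the composite
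\begin{equation}\label{ghost}
\Sigma\TR(\bM)\to\THH(\sD)\otimes V\otimes S^1_+\to\THH(\sD)\otimes V\otimes S^1
\end{equation}
of the projection to weight $m=1$ and the pinch map is, up to sign, the first ghost component.

By Proposition \ref{dgm}, the reduced $\TC$ of $\sD\otimes R$ is its reduced $K$-theory. Extend $\alpha_1\in\pi_q\SS$ to a map $V\to\SS$, and so to a ring map $R\to\SS$. The composite $R\to\SS\to\ZZ$ factors through the augmentation, and $\sS_0$ is $\ZZ$-linear. We obtain a map
\begin{equation*}
b\colon\Sigma\TR(\bM)\to\widetilde K.
\end{equation*}
\end{nul}

\begin{nul}\label{Phi} We now construct invariants that detect the image of $b$. In this paragraph and the next proof, $\THH$ is $p$-completed. Put $B=\THH(e;\gamma)^{h\mu}$, and let $I$ be the fiber of $B\to\THH(E_0;\gamma)$.

The Whitehead tower of $e$ filters $\THH(e;\gamma)$, with associated graded $\THH(E_0[u];\gamma)$. The piece of degree $m$ in $u$ is $2m$-connective, and $\mu$ acts on it by the $m$-th power of a faithful character. So $I$ is $(2p-2)$-connective. Its bottom homotopy group is the part of degree $p-1$ in the coinvariant ring of $\gamma$ on $E_0[u]$. Since $H$ acts trivially on $\FF_p[u]$, reduction modulo $\fm$ gives a map
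\begin{equation*}
\rho\colon I\to\Sigma^{2p-2}\FF_p.
\end{equation*}
It is $H'$-equivariant, and it is linear over $B\to\FF_p$. Composing the Dennis trace, the twisted trace and $\rho$, we obtain
\begin{equation*}
\Phi_\gamma\colon\widetilde K_{2p-2-j}\to H^j(H';\FF_p).
\end{equation*}
\end{nul}

\begin{prp}\label{detect} For $y\in\pi_{q-j}\TR(\bM)$, the class $\Phi_\gamma(b(y))$ is a unit multiple of the image of the first ghost component of $y$ under
\begin{equation*}
\THH(\sD)\otimes V\to(B\otimes V)^{hH'}\to(\Sigma^q\FF_p)^{hH'}.
\end{equation*}
\begin{proof} The trace of $b(y)$ comes from $\THH(\sD)\otimes\widetilde{\THH}(R)$. Since $\rho$ is $B$-linear, $\Phi_\gamma b$ is the product of the map $\THH(\sD)\to B^{hH'}\to\FF_p^{hH'}$ with the class
\begin{equation*}
\xi\in H^{2p-2}\bigl(BH'_+\otimes\widetilde{\THH}(R);\FF_p\bigr)
\end{equation*}
of the equivariant map $\widetilde{\THH}(R)\to I\to\Sigma^{2p-2}\FF_p$. The summands of weight $m\geq2$ are $2q$-connective, and $2q>2p-2$. So $\xi$ is supported on $V\otimes S^1_+$.

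The ring $\THH(e;\gamma)$ is the colimit of $e$ over the circle $B\langle\gamma\rangle$ in $E_\infty$ rings. It therefore receives a map from the same colimit formed in spectra. The map out of $V\otimes S^1_+$ factors through the latter, by way of the invariant map $V\to\tau_{\geq1}\SS\to(\tau_{\geq1}e)^{h\mu}$. Consequently $\xi$ is the restriction to $\langle\gamma\rangle\times H'$ of the class
\begin{equation*}
\xi_0\in H^{2p-2}\bigl(B(\langle g\rangle\times H')_+\otimes V;\FF_p\bigr)
\end{equation*}
of the equivariant map $V\to(\tau_{\geq1}e)^{h\mu}\to\Sigma^{2p-2}\FF_p$.

On the bottom cell of $V$, the class $\xi_0$ is the homomorphism $t_1$, up to a unit, since $[t_1]$ detects $\alpha_1$ in the Adams--Novikov spectral sequence. On the top cell it is the reduction modulo $\fm$ of the Toda bracket $\langle1,\alpha_1,p\rangle$, which is $v_1$ up to a unit. This is zero because $n\geq2$. Now $t_1$ vanishes on $H'$, and $t_1(\gamma)\neq0$. So $\xi$ is a unit multiple of the class of $V\otimes S^1_+\to V\otimes S^1\to\Sigma^{2p-2}\FF_p$. The result follows from \eqref{ghost}.
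\end{proof}
\end{prp}

\begin{thm}\label{main} Let $2p-1-n\leq i\leq2p-2$. The image of $K_i(\sK_n)\to K_i(L_n\SS)$ contains an infinite elementary abelian $p$-group.
\begin{proof} Put $j=2p-2-i$, so that $0\leq j\leq n-1$. Take any finite set of elements $\gamma=g^a$ as in \ref{F}. Choose the classes $y_\gamma$ of Corollary \ref{classes} with pairwise disjoint neighborhoods $U$. By Proposition \ref{detect}, $\Phi_\gamma(b(y_\gamma))$ is a unit multiple of the reduction of $c$, which is nonzero in $H^j(H';\FF_p)$. For $\gamma'\neq\gamma$ in the set, $\Phi_{\gamma'}(b(y_\gamma))=0$.

Let $N\subset\widetilde K_i$ be the subgroup generated by all the classes $b(y_\gamma)$ obtained in this way. It has $\FF_p$-quotients of arbitrarily large rank, so it is infinite. By \ref{M}, it is killed by a power of $p$. By Proposition \ref{loc}, the map $N\to K_i(L_n\SS)$ has finite kernel. Its image is thus an infinite group of bounded $p$-power exponent, and such a group contains an infinite elementary abelian subgroup.

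It remains to arrange that $N$ vanishes in $K_i(L_{n-1}\SS)$, since the kernel of $\Perf(L_n\SS)\to\Perf(L_{n-1}\SS)$ is $\sK_n$ \cite{HS99}. Let $E'$ be Morava $E$-theory of height $n-1$. Sections 1--3 apply without change to the cover $E\times E'$ of $\sM$. By flat descent and the uniqueness in Proposition \ref{idem}, this cover gives the same $\sS$, $\sD$ and summands $\varepsilon_U\bM$. Projection to $E'$ gives a map from $\bM$ to its analogue $\bM'$ at height $n-1$, formed with the same $P$ and $\lambda$. This map is compatible with $b$ and with the $\varepsilon_U$.

The value $w\lambda(\gamma)$ does not occur at heights less than $n$. So the colimit of the $\varepsilon_U\bM'$ over $U\ni\lambda(\gamma)$ is zero. After shrinking $U$, each $y_\gamma$ therefore maps to zero in $\pi_{q-j}\TR(\bM')$.
\end{proof}
\end{thm}

\begin{nul} The corollary of the introduction now follows. Suppose $n\geq2p-1$. Some object of $\sK_n$ has a nonzero torsion class in $K_0(L_n\SS)$. The class of a finite cell module is a multiple of the class of the unit, which has infinite order, so this object is not a finite cell module. Both $K_0(\sK_n)$ and $K_0(L_n\SS)$ have an infinite elementary abelian subquotient, and hence uncountably many subgroups. By Thomason's theorem \cite{Tho}, subgroups of $K_0$ correspond to dense triangulated subcategories.

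Suppose $n\geq2p$. Then $K_{-1}(\sK_n)$ and $K_{-1}(L_n\SS)$ are nonzero. On the other hand, let $\Lambda$ be regular with $\pi_0\Lambda$ noetherian. Then $K_{-1}(\Lambda)=K_{-1}(\pi_0\Lambda)=0$ by \cite[Th.~9.53]{BGT}. The truncated perfect $\Lambda$-modules have a bounded t-structure with noetherian heart, so their $K_{-2}$ vanishes \cite{AGH}. Hence $K_{-1}(L\Lambda)=0$.
\end{nul}


\section{The $K$-theory of $L_{K(n)}\SS$}

Below degree $-1$ we can dispense with the stack $\sM$ when detecting our classes.

\begin{thm} Let $2p-1-n\leq i\leq-2$. The image of $K_i(L_n\SS)\to K_i(\Perf(E)^{hG})$ contains an infinite elementary abelian $p$-group.
\begin{proof} The invariants $\Phi_\gamma$ factor through the relative $K$-theory of
\begin{equation*}
\Perf(e)^{hG}\to\Perf(E_0)^{hG}.
\end{equation*}
So the group $N$ above has infinite image in this relative $K_i$.

The ring $e$ is regular in the sense of \cite{BL}. Thus the truncated objects of $\Perf(e)^{hG}$ have a bounded t-structure, and so does $\Perf(E_0)^{hG}$. Both hearts are the noetherian category of finitely generated $E_0$-modules with a semilinear action of $G$. Neither category has negative $K$-groups \cite{AGH}.

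The quotient of $\Perf(e)^{hG}$ by its truncated objects is $\Perf(E)^{hG}$. Indeed, $(-)^{hG}$ commutes with inverting $u$, which gives full faithfulness, and connective covers give essential surjectivity. For $i\leq-2$, the relative $K_i$ is therefore isomorphic to $K_i(\Perf(E)^{hG})$. The image of $N$ in this group is infinite of bounded exponent.
\end{proof}
\end{thm}

The functor $\Perf(L_n\SS)\to\Perf(E)^{hG}$ factors through $\Perf(L_{K(n)}\SS)$, and then through the dualizable $K(n)$-local spectra. So $N$ has infinite image in $K_i$ of each of these. This completes the proof of the theorem of the introduction.

\end{document}
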